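\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newcommand{\n}{\nabla}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The $\sigma_2$-Yamabe flow]{Convergence of the $\sigma_2$-Yamabe flow\\ on manifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\s_2$-Yamabe flow converges to a metric of constant $\s_2$-curvature on every closed manifold of dimension $n\ge5$, for every admissible initial metric. Neither local conformal flatness nor a bound on the initial energy is assumed. The proof rests on a one-sided \L ojasiewicz inequality for the total $\s_2$-curvature which remains valid in the presence of bubbles.
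\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of a fully nonlinear version of the Yamabe flow. Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n$. The Schouten tensor of a metric $g$ is
\[S_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big),\]
and $\s_k(g)$ is the $k$th elementary symmetric function of the eigenvalues of $g^{-1}S_g$. We write $\Gamma_k^+$ for the cone $\{\s_1>0,\dots,\s_k>0\}$ and $\mathcal C_k$ for the set of smooth metrics in $[g_0]$ whose Schouten tensor lies in $\Gamma_k^+$ everywhere. Such metrics are called \emph{admissible}. Viaclovsky \cite{V} showed that for $k\neq n/2$ the equation $\s_k(g)=const$ is the Euler--Lagrange equation of
\[\mathcal F_k(g)=\vol(g)^{-\frac{n-2k}n}\int_M\s_k(g)\,dg\]
if $k\le2$, or if $g_0$ is locally conformally flat. Guan and Wang \cite{GW2} introduced the volume preserving flow
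\begin{equation}\label{flow}
\left\{\begin{array}{rcl}
\dfrac{d}{dt}g&=&-(\log\s_k(g)-\log r_k(g))\,g,\\[2mm]
g(0)&=&g_0,
\end{array}\right.
\end{equation}
where $\log r_k(g)$ is the mean value of $\log\s_k(g)$. We refer to it as the $\s_k$-Yamabe flow. The basic question is whether it converges for all admissible initial metrics.

For Hamilton's Yamabe flow this question has a long history. Chow \cite{Chow} and Ye \cite{Ye} treated locally conformally flat manifolds. Schwetlick and Struwe \cite{SS} treated dimensions three to five under an energy bound. Brendle \cite{Br1,Br2} obtained convergence for arbitrary initial metrics, using the positive mass theorem.

For $2\le k<n/2$, convergence from arbitrary admissible data has been known only in the locally conformally flat case. There it was proved by Guan--Wang \cite{GW2}, and related flows were treated by Guan--Wang \cite{GW3} and recently by Ge--Wang--Wei \cite{GWW}. These proofs obtain a gradient bound by moving planes, a method that needs conformal flatness. On general manifolds, Ge--Wang \cite{GeW} (for $n>8$) and Sheng--Trudinger--Wang \cite{STW} solved the $\s_2$-Yamabe problem with the help of modified flows, working below the energy of the round sphere, where bubbles cannot form. Compactness of the set of solutions has since been proved under a nonvanishing condition on the Weyl tensor \cite{Cpt}, but it fails in general by Deng--Lu--Wei \cite{DLW}.

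Our main result is the analogue of Brendle's theorem for $k=2$.

\begin{thm}\label{main}
Let $(M,g_0)$ be a closed connected manifold of dimension $n\ge5$ with $g_0\in\mathcal C_2$. Then the flow \eqref{flow} with $k=2$ has a solution $g(t)\in\mathcal C_2$ for all $t\ge0$, and $g(t)$ converges in $C^\infty(M)$ to a metric in $\mathcal C_2$ of constant $\s_2$-curvature.
\end{thm}

The assumption $n\ge5$ is the condition $k<n/2$. We do not treat dimensions three and four. The positive mass theorem enters once, through Brendle's test functions (Theorem \ref{brendle} below).

Theorem \ref{main} will be deduced from a statement about almost critical metrics. Put
\[f(g)=\Big(\frac{8\s_2(g)}{n(n-1)}\Big)^{1/2},\]
so that $f=1$ on the unit sphere $\Sp^n$, whose volume we denote by $\omega_n$. Define
\[\cI(g)=\vol(g)+\frac n4\int_M(f^2-1)\,dg,\qquad \delta(g)^2=\int_M(f-1)^2\,dg.\]
The critical points of $\cI$ are the metrics with $f=1$. Let $p=\frac{n+2}{n-2}$ and
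\[\hat U_{x,\lambda}=\Big(\frac{2\lambda}{\lambda^2+d(x,\cdot)^2}\Big)^{\frac{n-2}2}.\]

\begin{thm}\label{PS}
Let $(M,g_0)$ be as in Theorem \ref{main}. Suppose that $g_i=v_i^{4/(n-2)}g_0\in\mathcal C_2$ satisfy $\vol(g_i)\to V\in(0,\infty)$ and $\delta(g_i)\to0$. Then the following hold along a subsequence.
\begin{itemize}
\item[({\bf A}).] {\bf Bubble decomposition:} There are an integer $J\ge0$, points $x_i^j\in M$, scales $\lambda_i^j\to0$ and a function $v_\infty$ such that
\begin{equation}\label{dec}
\Big\|v_i-v_\infty-\sum_{j=1}^J\hat U_{x_i^j,\lambda_i^j}\Big\|_{p+1}\to0,\qquad V=\int_M v_\infty^{p+1}+J\omega_n.
\end{equation}
Either $v_\infty=0$, or $g_\infty=v_\infty^{4/(n-2)}g_0$ belongs to $\mathcal C_2$ and $f(g_\infty)=1$.
\item[({\bf B}).] {\bf One-sided \L ojasiewicz inequality:} There are $\gamma\in(0,1]$ and $C$, independent of $i$, such that
\begin{equation}\label{loj}
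\cI(g_i)\le V+C\,\delta(g_i)^{1+\gamma}.
\end{equation}
\end{itemize}
\end{thm}

Part ({\bf A}) is a fully nonlinear version of Struwe's global compactness theorem \cite{St}. It requires no pointwise control of the curvature. Part ({\bf B}) gives information even for exact solutions.

\begin{cor}\label{well}
The values of $\mathcal F_2$ on the metrics of constant $\s_2$-curvature in $\mathcal C_2$ form a nonempty well-ordered set. Its least element is $\inf_{\mathcal C_2}\mathcal F_2$.
\end{cor}

That an inequality like \eqref{loj} prevents concentration along a flow is the idea of Brendle \cite{Br1}, building on Simon \cite{Si}. His proof of the inequality expands the energy near a sum of bubbles and estimates their interactions. For $\s_2$ this is hard to imitate, because the linearized equation degenerates in the necks. We instead truncate the metric at the height of each bubble separately. By the Newton--MacLaurin inequality, $v_i$ is a supersolution of an approximate Yamabe equation, and this is enough to bound the energy of each truncation from above. In particular the test functions do not have to be admissible, and no interaction has to be computed. The weak limit is treated similarly, with G\aa rding's inequality. The volume lying above all the truncations is controlled by a localized Sobolev inequality for $\s_2$.

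\medskip

Section 2 contains the parabolic estimates and two integral estimates for admissible metrics. In Section 3 we show that weak limits of almost critical metrics are smooth and prove Theorem \ref{PS}({\bf A}). Theorem \ref{PS}({\bf B}) is proved in Section 4. Theorem \ref{main} and Corollary \ref{well} are proved in Section 5.

\medskip

\noindent{\it Notation:} From now on $k=2$ and $n\ge5$. Derivatives, norms, measures of sets and integrals refer to the background metric unless another metric is displayed. The letters $c,C$ denote positive constants which may change from line to line.

\section{Basic facts and integral estimates}

Let $\nu=n(n-1)/4$. For a symmetric matrix $W\in\Gamma_2^+$ and $\xi\in\R^n$ put
\[F(W)=(2\s_2(W)/\nu)^{1/2},\quad T(W)=\s_1(W)I-W,\quad Q(\xi)=\tfrac12|\xi|^2I-\xi\otimes\xi.\]
The inequality $|W|<\s_1(W)$ confines the eigenvalues of $W$ to $(-\frac{n-2}n\s_1,\s_1)$. Together with the inequalities of Newton--MacLaurin and G\aa rding, this gives, for $W,W'\in\Gamma_2^+$,
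\begin{equation}\label{alg}
\begin{gathered}
0<T(W)\le\tfrac{2(n-1)}n\s_1(W)I,\qquad F(W)\le\tfrac2n\s_1(W),\\
T(W):W'\ge\nu F(W)F(W'),\qquad T(W):Q(\xi)\ge c_n\s_1(W)|\xi|^2,
\end{gathered}
\end{equation}
where $c_n=\frac{(n-1)(n-4)}{2n}>0$. Also $Q(\xi)\in\Gamma_2^+$ for $\xi\ne0$.

The Schouten tensor of $g=e^{-2u}g_0$ is
\[W[u]=\n^2u-Q(\n u)+S_{g_0}.\]
We call $u$ admissible if $g$ is. We write $F[u]=F(W[u])$ and $f[u]=f(g)=e^{2u}F[u]$. Since
\[W[(1-s)u+sw]=(1-s)W[u]+sW[w]+s(1-s)Q(\n u-\n w),\]
the admissible functions form a convex set, on which $F[u]$ and $\log f[u]$ are concave. Hence the linearization $L_u$ of $\log F[\cdot]$ at $u$, which is elliptic and has no zeroth order term, satisfies
\begin{equation}\label{conc}
L_u(w-u)\ge\frac{F[w]}{F[u]}-1\qquad\text{for admissible }u,w.
\end{equation}

When $u$ is understood we abbreviate
\[\s_1=\s_1(W[u]),\qquad T=T(W[u]),\qquad P=|\n u|^2,\qquad m=e^{(4-n)u}.\]
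Taking the trace of $W[u]$ gives
\begin{equation}\label{trace}
0<\s_1=\Delta u-\tfrac{n-2}2P+\s_1(g_0).
\end{equation}
By integration and Green's formula, every admissible $u$ on $M$ therefore satisfies
\begin{equation}\label{unif}
\int_M\big(P+F[u]+(\max u-u)\big)\le C.
\end{equation}
If $g=v^{4/(n-2)}g_0$, the second inequality in \eqref{alg} reads
\begin{equation}\label{super}
\cL v\ge f\,v^p,\qquad\text{where }\ \cL=-\frac4{n(n-2)}\Delta+\frac{R_{g_0}}{n(n-1)}.
\end{equation}

By the contracted Bianchi identity, $T_g=\s_1(g)g-S_g$ is divergence free with respect to $g$. Consequently
\begin{equation}\label{var}
\frac d{dt}\int_Mf^2\,dg=-(n-4)\int_Mf^2u_t\,dg
\end{equation}
along any family $g=e^{-2u(t)}g_0$. If $w$ is another function and $\phi=u-w$, then $S_g=\n_g^2\phi+Q(\n\phi)+W[w]$. Contracting with $T_g$ and returning to the background metric, we find
\begin{equation}\label{comp}
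\dv(mT\n\phi)+m\,T:Q(\n\phi)+m\,T:W[w]=\nu f[u]^2e^{-nu}.
\end{equation}
We take $w=0$ and use that $S_{g_0}-cg_0\in\Gamma_2^+$ for small $c$. This gives
\begin{equation}\label{I}
\dv(mT\n u)+c\,m\s_1(1+P)\le\nu f^2e^{-nu}.
\end{equation}
A direct computation gives
\begin{equation}\label{II}
\begin{split}
\dv(mP\n u)&=m\Big(P(\s_1-\s_1(g_0))+2(W[u]-S_{g_0})(\n u,\n u)-\tfrac{n-4}2P^2\Big)\\
&\le m\big(3\s_1P+C-\tfrac14P^2\big).
\end{split}
\end{equation}
Integrated identities of this kind appear in \cite{GeW}.

The first lemma reduces all parabolic estimates to a $C^0$ bound. The bound for the speed follows \cite{GW2,GW3}, and the test function for the second derivatives is that of Chen \cite{Ch}.

\begin{lem}\label{par}
Let $\psi\in C^\infty(M\times\R)$, and let $u$ be an admissible solution of
\[u_t=\log F[u]-\psi(x,u)\]
on $M\times[0,t_*)$, $t_*\le\infty$, with $|u|\le K$. Then $W[u]$ stays in a compact subset of $\Gamma_2^+$, and $u(t)$ is bounded in every $C^l(M)$. The bounds depend only on $l$, $K$, $\psi$, $g_0$ and $u(0)$.
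\end{lem}

\begin{proof}
Put $\Box=\partial_t-L_u$ and choose $A$ with $|\psi_u|\le A-1$ for $|u|\le K$. By the equation and by \eqref{conc} with $w=0$,
\[\Box u_t=-\psi_uu_t,\qquad \Box u\ge u_t-1+ce^{-u_t}.\]
At a maximum of $u_t-Au$ attained at a positive time we get $u_t\le A$. At a minimum of $u_t+u$ attained at a positive time we get $ce^{-u_t}\le1+A|u_t|$. Hence $|u_t|\le C$ and $c\le F[u]\le C$.

Let $a^{ij}=T^{ij}/(2\s_2(W[u]))$ and $\mathcal T=\sum a^{ii}$. Then $\mathcal T\ge c$. By \eqref{trace}, $P\le C(1+|\n^2u|)$. Differentiating the equation and using the concavity of $\log F$, we obtain
\begin{align*}
\Box P&\le-2a^{ij}u_{ki}u_{kj}+C\mathcal T(1+|\n^2u|),\\
\Box\Delta u&\le2a^{ij}u_{ki}u_{kj}-\mathcal T|\n^2u|^2+C\mathcal T(1+|\n^2u|).
\end{align*}
The maximum principle bounds $\Delta u+P$ from above. Then \eqref{trace} bounds $P$ and $\s_1$, and hence $|W[u]|$. The equation is now uniformly parabolic and concave, so the Evans--Krylov and Schauder estimates apply.
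\end{proof}

The next estimate is local. It allows weights which decay slowly as $u\to-\infty$, and we will use such weights to discard concentration.

\begin{lem}\label{cacc}
There are $\beta>0$ and $C$, depending only on $g_0$ and uniform for $C^2$-nearby metrics, with the following property. Let $u$ be admissible on an open set $\Omega\subset M$. Let $\eta\in C_c^1(\Omega)$ with $0\le\eta\le1$ and $|\n\eta|\le\kappa$, and let $h>0$ be locally Lipschitz on $\R$ with $-q\le h'/h\le\beta$. Here $\kappa,q\ge1$ are constants. Then
\[\int\eta^4h(u)\,mP^2\le C\int\eta^4h(u)f^2e^{-nu}+Cq^2\kappa^4\int_{\supp\eta}h(u)\,m.\]
\end{lem}

\begin{proof}
For a small fixed $\e>0$, \eqref{I} and \eqref{II} give
\[\dv\big(m(T+\e PI)\n u\big)+c\,m(\s_1+P)P\le C(f^2e^{-nu}+m).\]
Multiply by $\eta^4h(u)$ and integrate by parts. The term containing $h'$ is at most $C\beta\int\eta^4hm(\s_1+P)P$, and it is absorbed if $\beta$ is small. Applying Cauchy's inequality to the term containing $\n\eta$, we get
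\[\int\eta^4hmP^2\le C\int\eta^4h(f^2e^{-nu}+m)+C\kappa^2\int\eta^2hm(\s_1+P).\]
Since $\s_1\le\Delta u+C$, another integration by parts gives
\[\int\eta^2hm\s_1\le C\int_{\supp\eta}hm(q\eta^2P+\kappa^2).\]
The lemma follows from $q\kappa^2\eta^2P\le\e'\eta^4P^2+q^2\kappa^4/\e'$ with $\e'$ small.
\end{proof}

We also need a Sobolev inequality for the part of a metric which lies above a given reference metric. The reference metric need not be admissible.

\begin{lem}\label{sob}
Let $\bar u$ and $\kappa\ge1$ be Lipschitz functions on $M$ with $|\n\bar u|\le C_0\kappa$ and $|\n\kappa|\le C_0\kappa^2$. For an admissible $u$ on $M$ put $\Sigma=\{\bar u-1<u<\bar u\}$ and
\[A=\int_{\{u<\bar u\}}f^2e^{-nu},\qquad B=\int_\Sigma\kappa^4m.\]
Then, with $C$ depending only on $g_0$ and $C_0$,
\[\Big(\int_{\{u\le\bar u-1\}}e^{-nu}\Big)^{\frac{n-4}n}\le C(A+B).\]
\end{lem}

\begin{proof}
Let $\zeta=\zeta(u-\bar u)$, where $\zeta(\cdot)$ is smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put
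\[X=\int\zeta^4mP^2,\qquad Z=\int\zeta^4m\s_1(1+P),\qquad Y=\zeta^2m^{1/4}.\]
For any nonnegative symmetric form $H$ we have
\begin{equation}\label{sq}
\zeta'H(\n u,\n u-\n\bar u)\le\tfrac14|\zeta'|H(\n\bar u,\n\bar u).
\end{equation}
So multiplying \eqref{I} by $\zeta^4$ gives $Z\le CA+C\int\psi\s_1$, with $\psi=\zeta^3|\zeta'|\kappa^2m$. We have $|\n\psi|\le C\zeta^2\kappa^2m(|\n u|+\kappa)1_\Sigma$. Using $\s_1\le\Delta u+C$, we find
\[\int\psi\s_1\le C\int_\Sigma\zeta^2\kappa^2m(P+\kappa^2)\le C(\sqrt{BX}+B).\]
Multiplying \eqref{II} by $\zeta^4$ gives in the same way $X\le C(Z+\int\zeta^4m+\sqrt{BX})$. Moreover $\int\zeta^4m\le\int Y^4+B$ and $\int|\n Y|^4\le C(X+B)$. By the Sobolev embedding of $W^{1,4}$, these estimates yield
\begin{equation}\label{XZ}
Z\le C(A+B+\sqrt{BX}),\qquad X+\|Y\|_{\frac{4n}{n-4}}^4\le C\Big(A+B+\int Y^4\Big).
\end{equation}

It remains to prove $\int Y^4\le C(A+B)$. Adding the same constant to $u$ and $\bar u$ multiplies both sides by the same factor. So we may assume $\int Y^4=1$ and $A+B\le1$, and we must bound $A+B$ from below. By \eqref{XZ}, $X$ and $\|Y\|_{4n/(n-4)}$ are bounded and $Z\le C\sqrt{A+B}$.

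Let $s=\max\{4,\frac{2(n-2)}{n-4}\}$ and $\Psi=\min\{Y,N\}^s$. For all large $N$ we have $\int_{\{Y<N\}}Y^4\ge\frac12$, and hence $\int\Psi\ge c$. By \eqref{trace},
\[c\le\int\Psi\s_1(g_0)=\int\Psi\s_1+\int\Big(\n\Psi\cdot\n u+\tfrac{n-2}2\Psi P\Big).\]
The first integral on the right is at most $N^{s-4}Z$. On $\{Y<N\}$, the inequality $\frac{s(n-4)}4\ge\frac{n-2}2$ and \eqref{sq} bound the last integrand by $CN^{s-4}Y^2m^{1/2}\kappa^21_\Sigma$. The integral of this function is at most $CN^{s-4}\sqrt B$. The set $\{Y\ge N\}$ contributes at most
\[CN^{s-2}\int_{\{Y\ge N\}}Y^2P\le CN^{s-2}X^{1/2}|\{Y\ge N\}|^{1/2}\le CN^{s-2-\frac{2n}{n-4}}.\]
The last exponent is negative. Fixing $N$ large, we conclude that $A+B\ge c$.
\end{proof}

Taking for $\bar u$ a large constant, we recover the Sobolev inequality of \cite{GeW,STW}:
\begin{equation}\label{gsob}
\vol(g)^{\frac{n-4}n}\le C\int_Mf^2\,dg\qquad\text{for }g\in\mathcal C_2.
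\end{equation}

\section{Local regularity of weak limits}

We use two known results about smooth admissible solutions of $f=1$.
\begin{itemize}
\item \emph{Local estimates} (Guan--Wang \cite{GW1}). If $u$ is a solution in a ball $B$, then $|\n u|^2+|\n^2u|\le C(1+e^{-2\inf_Bu})$ in the concentric ball of half the radius.
\item \emph{Liouville theorem} (Li--Li \cite{LL}). If $v^{4/(n-2)}|dx|^2$ is a solution on $\R^n$, then up to translation and dilation $v$ equals $U_*=(2/(1+|x|^2))^{(n-2)/2}$.
\end{itemize}
The local estimates cannot be applied to the metrics of Theorem \ref{PS}, since $f(g_i)$ is controlled only in $L^2$. We therefore construct exact solutions near a given point and show that they have the same limit.

\begin{pro}\label{reg}
Let $\bar g_i\to\bar g$ smoothly on a closed connected manifold $M'$, with $S_{\bar g}\in\Gamma_2^+$. Let $g_i=e^{-2u_i}\bar g_i$ be admissible on an open set $\Omega\subset M'$, and put $f_i=f(g_i)$. Assume that $u_i\to u$ almost everywhere and
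\[u_i\le C,\qquad\int_\Omega dg_i\le C,\qquad\int_\Omega(f_i-1)^2dg_i\to0.\]
Then $u$ agrees almost everywhere with a smooth admissible function, and $f(e^{-2u}\bar g)=1$.
\end{pro}

\begin{proof}
The hypotheses imply $\int_\Omega|f_i^2-1|dg_i\to0$. They also imply the following convergences in $L^1(\Omega)$:
\[u_i\to u,\qquad m_i\to m,\qquad F[u_i]=f_ie^{-2u_i}\to e^{-2u}.\]
Moreover, if $h$ is bounded and $h(s)\to0$ as $s\to-\infty$, then the functions $h(u_i)e^{-nu_i}$ are uniformly integrable.

\medskip
\noindent{\bf Step 1.} \emph{The function $u$ is locally bounded.}

By Lemma \ref{cacc} with $h=1$, the functions $m_i^{1/4}$ are bounded in $W^{1,4}_{loc}$. Apply the lemma again with
\[h(s)=\min\{e^{-qs},e^{qN},e^{\beta(s+N')}\}.\]
Let $i\to\infty$, using lower semicontinuity on the left side, and then let $N'\to\infty$. The inequality of Lemma \ref{cacc} then holds for $u$, with $f=1$ and $h(s)=e^{-q\max\{s,-N\}}$. For $Y=(h(u)m)^{1/4}$ the Sobolev inequality gives
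\[\|\eta Y\|_{\frac{4n}{n-4}}^4\le Cq^4\int e^{-4u}(\eta Y)^4+Cq^6\kappa^4\int_{\supp\eta}Y^4.\]
We now argue as Brezis and Kato \cite{BK}. Take $q=4$, and take $\eta$ supported in a ball on which $\int e^{-nu}$ is small. By H\"older's inequality the first term on the right is absorbed. Letting $N\to\infty$, we get $e^{-u}\in L_{loc}^{n^2/(n-4)}$. Thus the potential $e^{-4u}$ lies in $L^a_{loc}$ for some $a>n/4$, and Moser iteration of the same inequality gives $e^{-u}\in L^\infty_{loc}$.

In particular $u\in W^{1,4}_{loc}$. Since $\Delta u\ge-C$ in distributions, we may take $u$ to be upper semicontinuous.

\medskip
\noindent{\bf Step 2.} \emph{Construction of smooth solutions.}

Fix a ball $B_0\Subset\Omega$ centered at $x_0$, with $|u|\le K_0$ on $B_0$. Let $\rho$ be smooth on $M'$, equal to $d^2=d(x_0,\cdot)^2$ near $x_0$ and positive away from $x_0$. Put
\[b=\e\log(\rho+\tau^2)+K,\qquad0<\tau\le1.\]
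Near $x_0$,
\[W[b]=\frac{2\e}{d^2+\tau^2}\Big(I-\frac{2d^2}{d^2+\tau^2}\n d\otimes\n d+O(d^2+\e)\Big)+S_{\bar g}.\]
Since $n\ge5$, the matrix in parentheses lies in a compact subset of $\Gamma_2^+$ when $d$ and $\e$ are small. Away from $x_0$ we have $W[b]=S_{\bar g}+O(\e)$. So for a small fixed $\e<\frac12$, the function $b$ is admissible and $F[b]\ge c/(\rho+\tau^2)$, uniformly in $\tau$. We choose first $K$ large, and then $\tau$ and $r$ small, so that
\begin{gather*}
f[b]\ge2\ \text{ on }M',\qquad b<-K_0-1\ \text{ on }B_{3r}=B_{3r}(x_0),\\
b>K_0+1\ \text{ outside a compact subset of }B_0.
\end{gather*}

Let $\tilde u=\max\{u,b\}$ on $B_0$ and $\tilde u=b$ elsewhere. Choose smooth functions $\varphi_j$ decreasing to $\tilde u$. Choose $\theta\in C^\infty(M')$, $\theta\ge0$, with zero set $\overline{B_r}$. Choose $\pi\in C^\infty(\R)$ with $\pi(s)=0$ for $s\le0$, $\pi(s)>0$ for $s>0$, and $\pi(s)=s^2$ for $s\ge1$. We solve
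\begin{equation}\label{pen}
\log f[w_j]=j\theta\,\pi(w_j-\varphi_j)\qquad\text{on }(M',\bar g)
\end{equation}
by means of the flow $w_t=\log f[w]-j\theta\pi(w-\varphi_j)$, $w(0)=b$. Initially $w_t>0$, and this persists by the maximum principle. Hence $w>b$ for $t>0$ and, by \eqref{unif},
\begin{equation}\label{penb}
\int_{M'}\exp\big(j\theta\pi(w-\varphi_j)-2w\big)\le\int_{M'}F[w]\le C.
\end{equation}
By \eqref{unif} again, $w\ge\max w-C$ on at least half of the set $\{\theta\ge\frac12\max\theta\}$. So \eqref{penb} bounds $\max w$ independently of $j$ and $t$. By Lemma \ref{par}, the flow exists for all time and increases to a smooth admissible solution $w_j>b$ of \eqref{pen}.

The functions $w_j$ are bounded in $L^\infty$, and in $W^{1,2}$ by \eqref{unif}. A subsequence converges almost everywhere to a function $w$. Since $f[w_j]=1$ on $B_r$, the local estimates and the Evans--Krylov theorem show that $w$ is smooth and admissible on $B_r$, with $f[w]=1$. By \eqref{penb}, $w\le\tilde u$ almost everywhere outside $B_r$. It suffices to prove $w=u$ almost everywhere on $B_r$.

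\medskip
\noindent{\bf Step 3.} \emph{We have $\tilde u\le w_j$.}

Fix $j$ and let $L=L_{w_j}$. Apply \eqref{conc} to $w_j$ and $u_i$ with background $\bar g_i$, and let $i\to\infty$. We obtain, in distributions on $B_0$,
\[L(u-w_j)\ge\frac{e^{-2u}}{F[w_j]}-1\ge-2(u-w_j)-\log f[w_j].\]
By \eqref{pen}, $\log f[w_j]=a_j(w_j-\varphi_j)$ with a smooth function $a_j\ge0$. Since $u\le\varphi_j$, it follows that
\[(L+2-a_j)(u-w_j)\ge0\quad\text{on }B_0.\]
In the same way $(L+2-a_j)(b-w_j)\ge\log2$ on $M'$. Thus $\tilde u-w_j$ is a weak subsolution of $L+2-a_j$ on $M'$, while $w_j-b$ is a positive strict supersolution. The maximum principle, applied to their quotient, gives $\tilde u\le w_j$. Therefore, almost everywhere,
\[w\ge u\ \text{ on }B_r,\qquad w=u\ \text{ on }B_{3r}\setminus B_r.\]

\medskip
\noindent{\bf Step 4.} \emph{We have $w\le u$ on $B_r$.}

Suppose not. Then the essential infimum $\mu$ of $(u-b)/(w-b)$ on $B_r$ lies in $(0,1)$. For $s\in(\mu,1)$ put
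\[z_j=sw_j+(1-s)b,\qquad z=sw+(1-s)b.\]
By concavity $f[z_j]\ge2^{1-s}$. The set $\{u<z\}\cap B_r$ has positive measure, and $u-z\ge1-s$ on $B_{3r}\setminus B_r$. Also $u-z\ge-(s-\mu)\sup(w-b)$ on $B_r$. We fix $s$ so close to $\mu$ that
\begin{equation}\label{gap}
2^{1-s}e^{2(u-z)}>1\quad\text{almost everywhere on }B_{3r}.
\end{equation}

Let $\phi=u_i-z_j$, where $i$ is large depending on $j$. By \eqref{comp} and \eqref{alg}, with background $\bar g_i$,
\[\dv(m_iT\n\phi)+c_nm_i\s_1|\n\phi|^2\le\nu f_i\big(f_i-f[z_j]e^{2\phi}\big)e^{-nu_i}.\]
Here $T$ and $\s_1$ belong to $u_i$. Let $\chi(t)=\min\{(-t)_+,e^{c_nt/8}\}$, so that $\chi'\le c_n\chi/8$. Let $\eta\in C_c^\infty(B_{3r})$ equal $1$ on $B_{2r}$. We multiply by $\eta^2\chi(\phi)$ and integrate. Since $T\le2\s_1I$, the term with $\chi'$ is absorbed, and Cauchy's inequality gives
\begin{equation}\label{test}
\int\eta^2\chi(\phi)f_i\big(f[z_j]e^{2\phi}-f_i\big)dg_i\le C\int|\n\eta|^2\chi(\phi)\,m_i\s_1.
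\end{equation}

Put $E=\{\phi<0\}\cap\supp\n\eta$ and $\e_{ij}=\int_Em_i$. We use $\s_1\le\Delta u_i+C$, integrate by parts, and use the local bound for $\int m_i|\n u_i|^4$. The right side of \eqref{test} is then at most
\[C\int_Em_i\big(1+|\n u_i|^2+|\n u_i||\n z_j|\big)\le C\e_{ij}^{1/2}+C\e_{ij}^{1/4}\Big(\int_{B_{3r}}m_i|\n z_j|^2\Big)^{1/2}.\]
Recall that $m_i\to m$ in $L^1$, that $m$ is bounded on $B_{3r}$, and that $z_j$ is bounded in $W^{1,2}$. So the upper limit as $i\to\infty$ is at most $C|\{u\le z_j\}\cap\supp\n\eta|^{1/4}$, which tends to $0$ as $j\to\infty$. On the left side of \eqref{test} we may pass to the limit because $\chi(-\infty)=0$. The result is
\[\int\eta^2\chi(u-z)\big(2^{1-s}e^{2(u-z)}-1\big)e^{-nu}\le0.\]
This contradicts \eqref{gap}.
\end{proof}

\begin{proof}[Proof of $({\bf A})$ of Theorem \ref{PS}]
Write $g_i=e^{-2u_i}g_0$. By Lemma \ref{cacc} with $\eta=h=1$,
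\[\int_M|\n v_i|^2\le C\Big(\int_Mm_i|\n u_i|^4\Big)^{1/2}\vol(g_i)^{1/2}\le C.\]
We apply the profile decomposition for bounded sequences in $W^{1,2}$ (Solimini \cite{So}, G\'erard \cite{Ger}), which carries over to $M$ by a partition of unity. Along a subsequence it provides a weak limit $v_\infty$ and at most countably many nonzero profiles
\begin{equation}\label{prof}
V^j=\lim_{i\to\infty}(\lambda_i^j)^{\frac{n-2}2}v_i\big(\exp_{x_i^j}(\lambda_i^j\,\cdot)\big),\qquad\lambda_i^j\to0.
\end{equation}
The limits hold weakly in $W^{1,2}_{loc}(\R^n)$ and almost everywhere. The profiles satisfy
\[\sum_j\int|\n V^j|^2<\infty,\qquad V=\int v_\infty^{p+1}+\sum_j\int(V^j)^{p+1}.\]
After subtracting $v_\infty$ and the first $l$ rescaled profiles from $v_i$, the remainder tends to $0$ in $L^{p+1}$ as $i\to\infty$ and then $l\to\infty$.

By \eqref{super} and the weak Harnack inequality, the functions in \eqref{prof} are locally bounded below by positive constants. The rescaled background metrics converge to $|dx|^2$. Given $R$, we modify them outside $B_R$ so that they are Euclidean outside $B_{2R}$, and multiply them by $4(1+|x|^2)^{-2}$. This produces metrics on $\Sp^n$ converging to the round one, so Proposition \ref{reg} applies on $B_R$. Hence $V^j$ is a smooth entire solution. After adjusting $x_i^j$ and $\lambda_i^j$, the Liouville theorem gives $V^j=U_*$. There are therefore only finitely many profiles, and \eqref{dec} follows.

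If $v_\infty\ne0$, the weak Harnack inequality gives $u_i\le C$ on $M$, and Proposition \ref{reg} applies with $\Omega=M'=M$.
\end{proof}

\section{Proof of the inequality (\ref{loj})}

We keep the subsequence of the previous section and mostly suppress the index $i$. Thus $g=g_i$, $v=v_i$, $f=f(g_i)$ and $\delta=\delta(g_i)$. All limits are taken as $i\to\infty$, and all estimates hold for large $i$. Put
\[\Theta=\Big(1+\frac n4(f-1)\Big)^2,\qquad\|w\|^2=\int_M\Big(\frac4{n(n-2)}|\n w|^2+\frac{R_{g_0}}{n(n-1)}w^2\Big).\]
Since $R_{g_0}>0$, the norm $\|\cdot\|$ is equivalent to that of $W^{1,2}$. Since $n>4$, we have $\cI(g)\le\int_M\Theta\,dg$. As $\Theta\ge0$, we may estimate this integral by covering $M$ with overlapping sets.

We need the following test functions for the ordinary Yamabe functional.

\begin{thm}[Brendle \cite{Br1,Br2}]\label{brendle}
Let $(M,g_0)$ be closed with $R_{g_0}>0$. Each point of $M$ has a neighborhood $\mathcal O$ for which there are $\lambda_0$, $C$ and functions $U_{x,\lambda}\in W^{1,2}(M)$, depending continuously in $L^{p+1}$ on $(x,\lambda)\in\mathcal O\times(0,\lambda_0)$, such that
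\begin{itemize}
\item[(i)] $C^{-1}\hat U_{x,\lambda}\le U_{x,\lambda}\le C\hat U_{x,\lambda}$;
\item[(ii)] $\|U_{x,\lambda}-\hat U_{x,\lambda}\|_{p+1}\to0$ as $\lambda\to0$, uniformly in $x$;
\item[(iii)] $\|U_{x,\lambda}\|^2\le\omega_n^{2/n}\|U_{x,\lambda}\|_{p+1}^2$.
\end{itemize}
\end{thm}

The construction is given in \cite{Br1} for $n=5$ and in \cite{Br2} for $n\ge6$. In conformal normal coordinates, $U_{x,\lambda}$ is a standard bubble with a correction of relative size $O((\lambda+d)^2)$, glued to a multiple of the Green function. Properties (i) and (ii) are read off from this form. Property (iii) is Brendle's energy estimate. It uses the positive mass theorem, which is classical for $n\le7$ and for spin manifolds, and is proved in all dimensions in \cite{SY}. If $(M,g_0)$ is conformal to $\Sp^n$, one takes the exact solutions.

We first estimate the contribution of one bubble.

\begin{lem}\label{bub}
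Fix $j\in\{1,\dots,J\}$ and let $\hat U=\hat U_{x_i^j,\lambda_i^j}$. There are sets $G=G_i\subset\{v\le C\hat U\}$ such that $\int_{M\setminus G}\hat U^{p+1}\to0$ and
\[\int_G\Theta\,dg+c\Big(\int_{M\setminus G}\hat U^{p+1}\Big)^{\frac{n-2}n}\le\omega_n+C\delta^2.\]
\end{lem}

\begin{proof}
Write $x_i=x_i^j$ and $\lambda_i=\lambda_i^j$. We may assume that $x_i$ converges. Let $\xi_0=1$, and let $\xi_1,\dots,\xi_{n+1}$ be the coordinate functions of $\Sp^n$, regarded as functions on $\R^n$ by stereographic projection. We transplant them to a fixed small ball about $x_i$ by the chart $\exp_{x_i}(\lambda_i\,\cdot)$ and extend them by zero. For $(a,\xi,\mu)\in\R\times\R^n\times\R$ near $(1,0,1)$ put
\[U=a\,U_{\exp_{x_i}(\lambda_i\xi),\,\mu\lambda_i},\qquad w=\min\{v-U,\,U\}.\]
Note that $|w|\le U$. By \eqref{prof}, (i), (ii) and dominated convergence, the continuous maps
\[(a,\xi,\mu)\mapsto\Big(\int_Mw\,\hat U^p\xi_l\Big)_{0\le l\le n+1}\]
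converge uniformly near $(1,0,1)$ to the map with components
\[\int_{\R^n}\Big(U_*-a\mu^{-\frac{n-2}2}U_*\big(\tfrac{\cdot-\xi}\mu\big)\Big)U_*^p\xi_l.\]
This map has a nondegenerate zero at $(1,0,1)$, because the derivatives of the bubble in its parameters are nonzero multiples of the functions $U_*\xi_l$. By degree theory we can choose parameters tending to $(1,0,1)$ for which
\begin{equation}\label{orth}
\int_Mw\,\hat U^p\xi_l=0,\qquad0\le l\le n+1.
\end{equation}
With this choice $\|w\|_{p+1}\to0$ and $\|U-\hat U\|_{p+1}\to0$.

The conditions \eqref{orth} imply the standard estimate
\begin{equation}\label{coer}
p\int_M(U+|w|)^{p-1}w^2\le(1-c)\|w\|^2.
\end{equation}
Indeed, $(U+|w|)^{p-1}-\hat U^{p-1}\to0$ in $L^{n/2}$. If \eqref{coer} failed, the rescalings of $w/\|w\|$ would have a nonzero weak limit. Viewed on $\Sp^n$, this limit would be orthogonal to the spherical harmonics of degrees $0$ and $1$, and its Rayleigh quotient for $-\frac4{n(n-2)}\Delta+1$ would be at most $p$. This is impossible, since the eigenvalue of degree $1$ equals $p$.

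Let $G=\{v<2U\}$ and $y=U+w=\min\{v,2U\}$. We test \eqref{super} with $U-w=(2U-v)_+$. This function vanishes outside $G$, and $v=U+w$ on $G$. Hence
\[\|U\|^2-\|w\|^2\ge\int_M(U-w)fy^p=\int_Mfy^{p+1}-2\int_Mfwy^p.\]
Taylor's formula at $y$ gives
\[\tfrac2{p+1}U^{p+1}\le\tfrac2{p+1}y^{p+1}-2wy^p+p(U+|w|)^{p-1}w^2.\]
Combining these two inequalities with \eqref{coer}, we obtain
\[\int_M\Big(f-\frac2{p+1}\Big)y^{p+1}\le\Big(\|U\|^2-\frac2{p+1}\int_MU^{p+1}\Big)-c\|w\|^2+2\int_M(f-1)wy^p.\]
By (iii), the term in parentheses on the right is at most
\[\max_{t>0}\Big(\omega_n^{2/n}t^2-\frac2{p+1}t^{p+1}\Big)=\frac2n\omega_n.\]
Since $y\le v$, the last integral is at most $\delta(\int y^{p-1}w^2)^{1/2}\le C\delta\|w\|$. Finally,
\[\frac n2\Big(f-\frac2{p+1}\Big)=\Theta-\frac{n^2}{16}(f-1)^2.\]
It follows that
\[\int_G\Theta\,dg\le\int_M\Theta y^{p+1}\le\omega_n-c\|w\|^2+C\delta^2.\]
On $M\setminus G$ we have $w=U\ge c\hat U$. The Sobolev inequality completes the proof.
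\end{proof}

The weak limit may be a degenerate or unstable solution. For it we use a finite dimensional reduction, as in \cite{Si,Br1}.

\begin{lem}\label{base}
Suppose $v_\infty\ne0$. There are $\gamma\in(0,1]$ and sets $G=G_i\subset\{v\le C\}$ such that $|M\setminus G|\to0$ and
\[\int_G\Theta\,dg+c\,|M\setminus G|^{\frac{n-2}n}\le\vol(g_\infty)+C\delta^{1+\gamma}.\]
\end{lem}

\begin{proof}
For an admissible metric $h$ let $\cP_h=\nu^{-1}\dv_h(T_h\n\,\cdot)$. This operator is elliptic and self-adjoint. The linearization at $\phi=0$ of $(f^2-1)dg$, for $g=e^{-2\phi}g_\infty$, is $2(\cP_{g_\infty}+2)\phi\,dg_\infty$. Let $\cK$ be its kernel and $\Pi$ the $L^2(g_\infty)$-projection onto $\cK$. For small $z\in\cK$ the analytic implicit function theorem gives admissible metrics $g_z=e^{-2\phi_z}g_\infty$, depending analytically on $z$, with $\phi_0=0$ and
\[\Pi\phi_z=z,\qquad(f_z^2-1)\,dg_z=k_z\,dg_\infty,\qquad k_z\in\cK.\]
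Here $f_z=f(g_z)$. By \eqref{var}, the gradient of $z\mapsto\cI(g_z)$ is $-\frac{n(n-4)}4k_z$. The \L ojasiewicz inequality for analytic functions gives $\gamma\in(0,1]$ with
\begin{equation}\label{fin}
|\cI(g_z)-\vol(g_\infty)|\le C|k_z|^{1+\gamma}.
\end{equation}

Let $\Lambda$ be a smooth convex nondecreasing function with $\Lambda(s)=s$ for $s\ge-1$ and $\Lambda$ constant for $s\le-2$. Write $g=e^{-2\phi}g_z$ and put
\[w=\Lambda(\phi),\qquad G=\{\phi\ge-1\}.\]
Since $u_i\le C$, the functions $w$ are uniformly bounded. Near $z=0$ the maps $z\mapsto\Pi w$ converge uniformly to $z\mapsto-z$. Hence we can choose $z=z_i\to0$ with $\Pi w=0$. Then $w\to0$ almost everywhere and $k=k_z\to0$. In particular $|M\setminus G|\to0$. In the rest of this proof the background metric is $g_z$, and $\cP=\cP_{g_z}$.

Contract $S_g=S_{g_z}+\n^2\phi-Q(\n\phi)$ with $T_{g_z}$. By \eqref{alg},
\[\cP\phi\ge f_zfe^{-2\phi}-f_z^2+c|\n\phi|^2.\]
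Since $0\le\Lambda'\le1$ and $\Lambda''\ge0$, it follows that
\[\varrho:=\cP w-\Lambda'(\phi)\big(f_zfe^{-2\phi}-f_z^2\big)\ge c|\n w|^2.\]
Put $\cD=\int\varrho$. We expand to first order on $G$. Outside $G$ we use $|w|\ge1$, and on $\{\phi\ge-2\}$ we use that $dg$ and $dg_z$ are comparable. This gives
\begin{equation}\label{lin}
(\cP+2)w+\frac k2\frac{dg_\infty}{dg_z}=\varrho+(f-1)1_G+R,
\end{equation}
where
\[\|R\|_1\le C\mathcal R,\qquad\mathcal R=\|w\|_2^2+|k|^2+\delta^2.\]

The map
\[(\psi,k')\mapsto\Big((\cP+2)\psi+k'\frac{dg_\infty}{dg_z},\ \Pi\psi\Big)\]
from $W^{2,n}\times\cK$ to $L^n\times\cK$ is invertible for $z=0$, and hence uniformly invertible for small $z$. Let $(\psi,k')$ be the preimage of $(\operatorname{sign}w,\,k/|k|)$, where $k/|k|$ means $0$ if $k=0$. Then $\|\psi\|_\infty\le C$. Testing \eqref{lin} with $\psi$ and using $\Pi w=0$, we obtain
\[X:=\|w\|_1+|k|\le C(\cD+\delta+\mathcal R).\]
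By interpolation, $\|w\|_2^2\le\e\cD+C_\e\|w\|_1^2$ for every $\e>0$. As $X\to0$, we conclude that $X\le C(\cD+\delta)$. Distinguishing the cases $\cD\ge\delta$ and $\cD<\delta$, we find
\begin{equation}\label{small}
\mathcal R+|k|^{1+\gamma}\le\e\cD+C_\e\delta^{1+\gamma}
\end{equation}
for every $\e>0$ and all large $i$.

Finally, we expand $\Theta e^{-n\phi}$ and integrate \eqref{lin} over $M$:
\begin{align*}
\int_G\Theta\,dg&=\int_M\Big(1+\frac n2(f-1)1_G-nw\Big)dg_z+O(\mathcal R)\\
&=\cI(g_z)-\frac n2\cD+O(\mathcal R).
\end{align*}
By \eqref{fin} and \eqref{small}, this is at most $\vol(g_\infty)-\cD+C\delta^{1+\gamma}$. The lemma follows, since
\[|M\setminus G|^{\frac{n-2}n}\le\|w\|_{p+1}^2\le C(\cD+\|w\|_2^2)\le C(\cD+\delta^{1+\gamma}).\qedhere\]
\end{proof}

\begin{proof}[Proof of $({\bf B})$ of Theorem \ref{PS}]
Let $E$ be the complement of the union of the sets $G$ given by Lemma \ref{bub}, for $j=1,\dots,J$, and by Lemma \ref{base}, if $v_\infty\ne0$. If $v_\infty=0$ put $\iota=0$ and $\gamma=1$. Otherwise put $\iota=1$. Define
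\[\hat v=\iota+\sum_{j=1}^J\hat U_{x_i^j,\lambda_i^j},\qquad\cM=\int_E\hat v^{p+1}.\]
Since $V>0$, we have $\hat v>0$. The two lemmas show that $\cM\to0$ and that $\{v>K\hat v\}\subset E$ for a fixed $K$. Together with \eqref{dec} they also give $\int_Edg\to0$ and
\begin{equation}\label{sum}
\int_{M\setminus E}\Theta\,dg+c\,\cM^{\frac{n-2}n}\le V+C\delta^{1+\gamma}.
\end{equation}

It remains to estimate the volume of $E$. We apply Lemma \ref{sob} with
\[e^{-\frac{n-2}2\bar u}=K\hat v,\qquad\kappa=1+\sum_{j=1}^J\big(\lambda_i^j+d(x_i^j,\cdot)\big)^{-1}.\]
Its hypotheses hold with $C_0$ independent of $i$. Since $v\le C\hat v$ on $\{u>\bar u-1\}$, we get
\begin{equation}\label{volE}
\int_Edg\le C\cM+C(A+B)^{\frac n{n-4}}.
\end{equation}
Here, with $\ell=\hat v^{2/(n-2)}$,
\[A\le2\int_Edg+2\delta^2,\qquad B\le C\int_E\kappa^4\ell^{n-4}.\]

For $4<a<n$ the integrals $\int_M\kappa^a\ell^{n-a}$ are bounded. To see this, note that a product of two decreasing radial functions with different centers is at most the sum of the two products with a common center. Scaling then reduces the claim to
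\[\int_{\R^n}|x|^{-a}(1+|x|^2)^{a-n}dx<\infty.\]
By H\"older's inequality, $B\le C\cM^{1-4/a}$. We choose $a$ so close to $n$ that $(1-\frac4a)\frac n{n-4}>\frac{n-2}n$. Since $A\to0$, the inequality \eqref{volE} gives
\[\int_Edg=o\big(\cM^{\frac{n-2}n}+\delta^2\big).\]
As $\int_E\Theta\,dg\le C(\int_Edg+\delta^2)$, the inequality \eqref{loj} follows from \eqref{sum}.
\end{proof}

\section{Convergence of the flow}

With $g=e^{-2u}g_0$, the flow \eqref{flow} takes the form
\begin{equation}\label{uflow}
u_t=\log f[u]-\bar c(t),\qquad u(0)=0,
\end{equation}
where $\bar c(t)$ is the mean value of $\log f$ with respect to $g(t)$. Consider first the unnormalized equation
\begin{equation}\label{unn}
\tilde u_t=\log F[\tilde u]+2\tilde u,
\end{equation}
with $\tilde u(0)=0$. It has an admissible solution for a short time. Comparison with spatially constant functions gives $|\tilde u|\le Ce^{2t}$, so the solution exists for all time by Lemma \ref{par}. Adding the function of $t$ which keeps the volume fixed, we obtain a global admissible solution of \eqref{uflow}.

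Let $V=\vol(g(t))$, and let $\bar a(t)$ be the mean value of $f^2$. By \eqref{var},
\begin{equation}\label{diss}
\frac d{dt}\int_Mf^2dg=-\frac{n-4}2D,\qquad D=\int_M(f^2-\bar a)\log\frac{f^2}{\bar a}\,dg\ge0.
\end{equation}
By \eqref{gsob}, $\bar a(t)$ decreases to a positive limit. The flow commutes with constant rescalings of the metric, so we may assume that this limit is $1$. Put $\cE=V(\bar a-1)$. Then $\cE$ decreases to $0$, $\int_0^\infty D\,dt<\infty$, and $\cI(g)=V+\frac n4\cE$.

We have $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$ for $x,y>0$, and $s(e^s-1)\ge c\min\{s^2,|s|\}$ for $s\in\R$. These inequalities give
\begin{equation}\label{elem}
\delta(g)\le\sqrt D+C\cE,\qquad\int_M\Big|\log\frac{f^2}{\bar a}\Big|\,dg\le C(\sqrt D+D).
\end{equation}

\begin{pro}\label{L1}
The functions $e^{-nu(t)}$ converge in $L^1(M)$ as $t\to\infty$.
\end{pro}

\begin{proof}
We claim that there is $\gamma_0\in(0,1)$ such that $\cE\le D^{(1+\gamma_0)/2}$ for all large $t$. Otherwise there are $t_i\to\infty$ with
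\[\cE(t_i)>D(t_i)^{(1+1/i)/2}.\]
Then $D(t_i)\to0$, and $\delta(g(t_i))\to0$ by \eqref{elem}. Along a subsequence, Theorem \ref{PS} gives
\[\cE(t_i)\le CD(t_i)^{(1+\gamma)/2}+C\cE(t_i)^{1+\gamma}.\]
The last term can be absorbed, and we reach a contradiction for large $i$.

By the claim and \eqref{diss}, for large $t$ we have
\[-\frac d{dt}\cE^{\frac{\gamma_0}{1+\gamma_0}}\ge c\sqrt D\]
as long as $\cE>0$. If $\cE$ vanishes at some time, then $D=0$ from that time on. In either case $\int_0^\infty\sqrt D\,dt<\infty$. By \eqref{elem},
\[\int_M|\partial_te^{-nu}|=n\int_M|u_t|\,dg\le C(\sqrt D+D),\]
and the right side is integrable in $t$.
\end{proof}

Proposition \ref{L1} excludes concentration of volume. We must still exclude thin spikes which carry almost no volume.

\begin{pro}\label{C0}
The functions $u(t)$ are bounded in every $C^l(M)$, and $W[u(t)]$ stays in a compact subset of $\Gamma_2^+$.
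\end{pro}

\begin{proof}
By \eqref{elem}, $|\bar c|\le C(1+D)$. Hence the function
\[e(t)=-\int_t^\infty e^{2(t-s)}\bar c(s)\,ds\]
is bounded. It satisfies $e'=2e+\bar c$, so $\tilde u=u+e(t)$ solves \eqref{unn}. By Lemma \ref{par}, it suffices to bound $|u|$.

We begin with an estimate familiar from the K\"ahler--Ricci flow (see \cite{GZ}). Fix $t_0\ge0$, let $\alpha(t)=\frac12(1-e^{-2(t-t_0)})$, and put
\[H=\alpha\tilde u_t-(\tilde u(t)-\tilde u(t_0))-(t-t_0).\]
We have $(\partial_t-L_u)\tilde u_t=2\tilde u_t$ and $\alpha'+2\alpha=1$. Therefore, by \eqref{conc},
\[(\partial_t-L_u)H=L_u(\tilde u(t)-\tilde u(t_0))-1\le0.\]
Since $H(t_0)=0$, we get $H\le0$ for $t\ge t_0$. Taking $t=t_0+1$ yields
\begin{equation}\label{harn}
f^2(t)\le Ce^{\vartheta(u(t)-u(t-1))}\quad\text{for }t\ge1,\qquad\vartheta=\frac4{1-e^{-2}}<5\le n.
\end{equation}
For $q>n$, Young's inequality then gives
\[f^2(t)e^{-qu(t)}\le C(e^{-qu(t)}+e^{-qu(t-1)}).\]
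For $t\le1$ the function $f$ is bounded.

Fix $t_*<\infty$, and for $q>n$ put
\[Y_q=1+\sup_{0\le t\le t_*}\int_Me^{-qu(t)},\qquad q^*=\frac{n(q-4)}{n-4}.\]
Apply Lemma \ref{cacc} with $\eta=1$ and $h(s)=e^{-(q-n)s}$, and apply the Sobolev inequality to $e^{-(q-4)u/4}$. This gives
\begin{equation}\label{moser}
Y_{q^*}^{\frac{n-4}n}\le Cq^6Y_q,
\end{equation}
with $C$ independent of $q$ and $t_*$. By H\"older's inequality,
\[Y_q\le Ce^{qN}+\sup_{t\ge0}\Big(\int_{\{u(t)<-N\}}e^{-nu(t)}\Big)^{4/n}\,Y_{q^*}^{\frac{n-4}n}.\]
By Proposition \ref{L1}, the family $e^{-nu(t)}$ is uniformly integrable, so the supremum tends to $0$ as $N\to\infty$. Taking $q=n+1$ and $N$ large, we bound $Y_{n+1}$ independently of $t_*$.

Since $q^*-n=\frac n{n-4}(q-n)$, the inequality \eqref{moser} can be written as
\[Y_{q^*}^{1/(q^*-n)}\le(Cq^6)^{1/(q-n)}Y_q^{1/(q-n)}.\]
Iterating from $q=n+1$ gives $u\ge-C$ for all $t$. Because $\int e^{-nu}=V$, it follows that $u\le C$ on a set of measure at least $c$. Then \eqref{unif} gives $u\le C$ on $M$.
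\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{C0}, the family $u(t)$ is precompact in $C^\infty(M)$, and its limit points are admissible. By Proposition \ref{L1}, it has only one limit point as $t\to\infty$. So $g(t)$ converges smoothly to a metric in $\mathcal C_2$. Since $\int_0^\infty D\,dt<\infty$, the limit satisfies $D=0$, that is, its $\s_2$-curvature is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{well}]
The set of values is nonempty by Theorem \ref{main}. Normalize the solutions by $f=1$. Then
\[\mathcal F_2(g)=\frac{n(n-1)}8\vol(g)^{4/n},\qquad\cI(g)=\vol(g),\qquad\delta(g)=0,\]
and $\vol(g)\ge c$ by \eqref{gsob}. If the volumes of a sequence of solutions decreased strictly to a limit $V$, then \eqref{loj} would give $\vol(g_i)\le V$ along a subsequence, which is impossible. So the set of values is well-ordered. Finally, start the flow at any $g\in\mathcal C_2$. By Theorem \ref{main} and \eqref{diss}, its limit is a solution whose value does not exceed $\mathcal F_2(g)$. Hence the least value is $\inf_{\mathcal C_2}\mathcal F_2$.
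\end{proof}

\end{document}
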